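\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\RR{{\mathbb R}}
\def\Sp{{\mathbb S}_\pi}
\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\f{\varphi}
\def\th{\theta}
\def\Win{W^{\rm in}}
\def\Wout{W^{\rm out}}

\title{An Algebraic Derivation\\ of Factorized Scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the factorization of the $S$-matrix from a single conservation law, for local nets of von Neumann algebras on the two-dimensional Minkowski spacetime. The net has finitely many massive particles, whose masses may be embedded in the continuum, and its incoming two-particle states are assumed to be outgoing scattering states. Suppose that there is one local charge of spin $|s|>2$ which annihilates no particle. Then there is no particle production, masses and rapidities are individually conserved, and the $n$-particle $S$-matrix is a product of two-particle matrices which satisfy the Yang--Baxter equation. No macrocausality, analyticity or smoothness of the $S$-matrix is assumed. The same conclusion follows, with no local charge given, from one purely transmitting defect whose transmission factors are diagonal and are not mere displacements. In particular an asymptotically complete theory of one neutral particle is either integrable or has only trivial defects of this kind.
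\end{abstract}

\section{Introduction}

The bootstrap approach to two-dimensional Quantum Field Theory \cite{ZZ} rests on a principle: conservation laws of higher spin forbid particle production and force the $S$-matrix to factorize into two-particle scatterings. The constructions of \cite{Le,AL} take such an $S$-matrix as their input. The purpose of this paper is to prove the principle from locality and the spectrum condition.

The physical reasons for it are well understood. Kulish \cite{Ku} related factorization to infinite families of conservation laws. Shankar and Witten \cite{SW} observed that a charge of higher spin displaces a wave packet by an amount depending on its momentum, so that a multiple collision can be pulled apart into distant pair collisions. Parke \cite{Pa} argued along these lines that two charges of different higher spin are enough, and L\"uscher \cite{Lu} treated the non-local charges of the sigma model. These arguments are at the physical level of rigor. Iagolnitzer's derivation \cite{Ia} takes macrocausality of the $S$-matrix as a hypothesis. We know of no derivation from the axioms of Local Quantum Physics.

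We follow the picture of Shankar and Witten. The difficulty is to carry a many-particle state through a collision about which almost nothing is known. The two-particle $S$-matrix is a priori only measurable, so the outgoing wave packets need not have rapidly decreasing tails, while the norms of the Haag--Ruelle operators grow with time. We work instead on states of bounded energy, where an estimate of Buchholz \cite{Bu} bounds these operators uniformly by the $L^2$-norm of the wave function. Each collision can then be treated up to an error that merely tends to zero. The conservation law turns the resulting asymptotic equality into an exact one.

Our second source of conservation laws is a defect. A unitary $V$ that commutes with the translations and maps a wedge algebra into itself can be used to twist the observables on one side of a timelike line. Such unitaries were introduced for chiral theories in \cite{LW}, where their one-particle action was shown to be given by inner functions, and they were used for massive models in \cite{Ta}. They describe purely transmitting defects. These are usually studied in a bulk theory that is assumed to be integrable \cite{DMS}. We show that this assumption is forced. The transmission factors may be very irregular on the real line, but their moduli inside the strip give analytic conserved quantities.

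Section \ref{creation} sets up the creation operators, Section \ref{conserved} produces the conserved quantities, and the main result is Theorem \ref{main}. We consider particles in the vacuum sector only, so solitons are not covered. We also assume, and do not prove, that incoming two-particle states are outgoing scattering states. This holds in any asymptotically complete theory.

\section{Creation operators along trajectories}\label{creation}

Let $\O\mapsto\A(\O)$ be an isotonous, local net of von Neumann algebras on the double cones of $\RR^{1+1}$, acting on $\H$. It is covariant under a strongly continuous, positive energy representation $U$ of the connected Poincar\'e group. The vacuum $\Omega$ is the only translation invariant vector up to a multiple, and it is cyclic for the net. We write $U(t,x)=e^{i(tH-xP)}$, $M=(H^2-P^2)^{1/2}$ and $A(y)=U(y)AU(y)^*$. A local operator $A$ is \emph{smooth} if $y\mapsto A(y)$ is $C^\infty$ in norm.

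We fix finitely many positive eigenvalues $m$ of $M$, the \emph{masses}, and denote by $E_1$ the projection onto the sum $\H_1$ of their eigenspaces. We make two standing assumptions.
\begin{itemize}
\item The multiplicities are finite. Thus $\H_1=L^2(\RR,d\th)\otimes K$ with $K=\bigoplus_mK_m$ finite-dimensional. On the $K_m$-valued functions $(H,P)=(m\cosh\th,m\sinh\th)$, and the boosts translate $\th$.
\item Herbst's condition \cite{He} holds: the vectors $E_1A\Omega$ are total in $\H_1$, as $A$ runs over the local operators for which there are $C,\kappa>0$ with
\begin{equation}\label{herbst}
\big\|1_{(0,\e]}(|M-m|)A\Omega\big\|\le C\e^\kappa,\qquad \e>0,
\end{equation}
for every mass $m$. This is automatic for isolated masses.
\end{itemize}
Below $C$ and $\kappa$ denote positive constants whose values may change.

\begin{lemma}\label{B}
Let $m$ be a mass, $(e_\a)$ a basis of $K_m$ and $\th_0\in\RR$. There are a compact interval $I$ around $\th_0$ and operators
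\[
B_\a=\sum_\b\int\chi_{\a\b}(y)A_\b(y)\,d^2y
\]
such that $E_1B_\a\Omega=e_\a$ on $I$. Here the finitely many $A_\b$ are smooth local operators satisfying \eqref{herbst}, and the $\chi_{\a\b}$ are Schwartz functions. The energy-momentum transfer of $B_\a$ lies in a compact subset of the open forward cone, which meets no other mass shell of $\H_1$ and can be taken arbitrarily thin around the shell $m$.
\end{lemma}
\begin{proof}
Average the operators in \eqref{herbst} over the Poincar\'e group with compactly supported smooth functions. We get smooth local operators $A$, still satisfying \eqref{herbst}, for which $E_1A\Omega$ is a smooth function of $\th$. These functions form a total, boost invariant set, so their values at $\th_0$ span $K$. Choose $A_\b$ whose $K_m$-components form a basis near $\th_0$. Then choose the Fourier transforms of the $\chi_{\a\b}$ with small support, so that on the shell they invert this basis over $I$.
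\end{proof}

We call such an interval \emph{admissible}. For $g=\sum g_\a e_\a$ supported in $I$, regarded as a function of $p=m\sinh\th$, and $\omega(p)=(p^2+m^2)^{1/2}$, set
\[
g_\a(t,x)=\frac1{2\pi}\int e^{i(px-t\omega(p))}g_\a(p)\,dp,\qquad
a(g,t)=\sum_\a\int g_\a(t,x)B_\a(t,x)\,dx .
\]

Let now $K=\bigoplus_aK_a$ be an orthogonal decomposition into \emph{species}, each contained in some $K_m$, with $m=m_a$. Let $q$ be the operator on $\H_1$ that multiplies the species $a$ by a real-valued, real analytic function $q_a(\th)$. We set
\[
v(\th)=\tanh\th,\qquad u_a(\th)=\frac{dq_a}{dp}=\frac{q_a'(\th)}{m_a\cosh\th}.
\]
The pair $(m_a,u_a)$ is the \emph{type} of $a$. We fix $h\in C_c^\infty(-1,1)$ with $\int h=1$. For $N\ge0$ and $t\in\RR$ we define
\[
\rho=1+N+|t|,\qquad b_N(g,t)=\int h(\sigma)\,a\big(e^{iNq}g,\,t+\sigma\rho^{1/2}\big)\,d\sigma .
\]
For $N=0$ these are the time averaged creation operators of \cite{He,Dy}. Given disjoint admissible intervals $I_1>\dots>I_n$ and $f_j$ supported in $I_j$, we put
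\[
J_N(t)\,f_1\otimes\dots\otimes f_n=b_N(f_1,t)\cdots b_N(f_n,t)\Omega .
\]

All these operators change the energy by a bounded amount. In any given argument only vectors of energy below some constant $E_*$ occur, and we denote by $\|X\|_*$ the norm of $X$ on this subspace.

We use the following result \cite[Lemma 2.2]{Bu}. If $B$ is almost local, with compact energy-momentum transfer in the open forward cone, then
\begin{equation}\label{buch}
\int\|B(t,x)^*\psi\|^2dx\le C\|\psi\|^2
\end{equation}
for all $t$ and all $\psi$ of energy at most $E_*$.

\begin{lemma}\label{prop}
The following hold with constants independent of $N$ and $t$.
\begin{itemize}
\item[$(i)$] The norms $\|\cdot\|_*$ of $a(g,t)$, $b_N(g,t)$ and their adjoints are at most $C\|g\|$. The map $J_N(t)$ extends to the Hilbert tensor product with norm at most $C$, and so does the map with the factors in any other order.
\item[$(ii)$] $\|b_N(g,t)\Omega-e^{iNq}g\|\le C\rho^{-\kappa}\|g\|_\infty$, and $b_N(g,t)^*\Omega=0$.
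\item[$(iii)$] Let $g$ be smooth and of a single type $(m,u)$. Then $b_N(g,t)=\sum_\b\int\chi_\b(y)A_\b(y)d^2y$ with $\|\chi_\b\|_1\le C\rho$. For every $\e>0$ and every $k$, the $L^1$-norm of $\chi_\b$ outside the $\e\rho$-neighborhood of the segment
\[
D(N,t)=\big\{(t,\;tv(\th)-Nu(\th)):\th\in I\big\}
\]
is $O(\rho^{-k})$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Iterating \eqref{buch} gives
\[
\int\|B(t_n,x_n)^*\cdots B(t_1,x_1)^*\psi\|^2\,d^nx\le C^n\|\psi\|^2
\]
for arbitrary times and any choice of the operators $B$. Now use the Cauchy--Schwarz inequality and the Plancherel theorem, and average over the times.

$(ii)$ We have $a(g,t)\Omega=e^{it(H-\omega(P))}\sum_\a g_\a(P)B_\a\Omega$, and its component in $\H_1$ is $g$. On the spectral support of $B_\a\Omega$ the quantities $|H-\omega(P)|$ and $|M-m|$ are comparable. So the time average multiplies the remaining component by a function bounded by $C(1+\rho^{1/2}|M-m|)^{-1}$. Split at $|M-m|=\rho^{-1/4}$ and use \eqref{herbst}. The second claim follows from the spectrum condition.

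$(iii)$ For $|t'-t|\le\rho^{1/2}$ the phase $px-t'\omega(p)+Nq$ has $p$-derivative $x-t'v+Nu$, and its higher derivatives are $O(\rho)$. For large $\rho$ and at distance at least $\e\rho/2$ from the segment, integration by parts bounds the wave function by $C_k(\rho+|x|)^{-k}$. Elsewhere it is bounded. Convolution with the Schwartz functions $\chi_{\a\b}$ gives the claim.
\end{proof}

Consider two segments, with comparable values of $\rho$. We say that they are \emph{separated} if $|x-x'|\ge|t-t'|+\e\rho$ for all their points, with a fixed $\e>0$. By $(iii)$ and locality the corresponding operators, or their adjoints, then commute up to $O(\rho^{-k})$ for every $k$.

\begin{lemma}\label{exchange}
Let $b_j,b'_j$ $(1\le j\le n)$ and $c_1,\dots,c_r$ be operators that raise the energy by a bounded amount and have $\|\cdot\|_*\le C$. Suppose that $b_j$ and $b'_j$ commute, up to $\delta$ in $\|\cdot\|_*$, with $b_k,b'_k$ for $k\ne j$ and with all the $c_l$. Then
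\[
\|(b_1\cdots b_n-b'_1\cdots b'_n)\,c_1\cdots c_r\Omega\|\le C'\big(\delta+\max_j\|(b_j-b'_j)\Omega\|\big).
\]
Changing the order of the $b_j$ changes the vector by at most $C'\delta$.
\end{lemma}
\begin{proof}
Replace one factor at a time, and commute $b_j-b'_j$ to the right until it reaches $\Omega$. The last claim is immediate.
\end{proof}

By a \emph{test vector} we mean $F=f_1\otimes\dots\otimes f_n$, with each $f_j$ smooth, of a single type and supported in $I_j$.

\begin{lemma}\label{flight}
Let $F$ be a test vector. Suppose that its $n$ segments are pairwise at distance at least $\e\rho$ for all $t$ in an interval, possibly unbounded. Then $J_N(t)F$ varies on this interval by at most $C\rho_0^{-\kappa}$, where $\rho_0$ is the minimum of $\rho$ there.
\end{lemma}
\begin{proof}
The segments move slower than light. So if $|t'-t|\le\e\rho/4$, segments with different labels at the times $t,t'$ are separated. Lemmas \ref{prop} and \ref{exchange} give $\|J_N(t)F-J_N(t')F\|\le C\rho^{-\kappa}$. Summing over such steps gives at most $C\rho_0^{-\kappa}+C\int\rho^{-\kappa-1}dt$.
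\end{proof}

Let $\F=\bigoplus_n\F_n$ with $\F_n=L^2(\{\th_1>\dots>\th_n\})\otimes K^{\otimes n}$. The test vectors are total in $\F$. By Lemma \ref{flight} the limits
\[
\Win F=\lim_{t\to-\infty}J_0(t)F,\qquad \Wout F=\lim_{t\to+\infty}J_0(t)F
\]
exist, and by Lemma \ref{exchange} they do not depend on the choices made. They define isometries $\F\to\H$ that intertwine the translations. This is Haag--Ruelle theory; Appendix \ref{fock} gives a proof in the present setting. The $S$-matrix is
\[
S=(\Wout)^*\Win .
\]
We write $Q_0=\sum_jq_{a_j}(\th_j)$ for the second quantization of $q$ on $\F$. For fixed $N$ the operators $b_N(g,t)$ and $b_0(e^{iNq}g,t)$ differ only in the length of the time average. So Lemma \ref{exchange} also gives
\begin{equation}\label{limN}
\lim_{t\to\mp\infty}J_N(t)F=W^{\rm in/out}e^{iNQ_0}F .
\end{equation}

\section{Conserved quantities}\label{conserved}

We say that $q$ is \emph{conserved} if $S$ commutes with $e^{i\lambda Q_0}$ for all real $\lambda$. We say that $q$ is \emph{dispersive} if no $q_a$ is a linear combination of $1$, $e^\th$ and $e^{-\th}$. Equivalently, no $u_a$ is an affine function of $v$; by analyticity, $u_a$ is then affine on no interval.

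\subsection{Local charges}

A \emph{local charge} is a symmetric operator $Q$ on $\bigcap_kD(H^k)$ with the following properties. It commutes with the translations, $Q\Omega=0$, the operator $Q(1+H)^{-r}$ is bounded for some $r$, and
\begin{equation}\label{double}
[[Q,A_1],A_2]=0
\end{equation}
whenever $A_1,A_2$ are smooth and localized in double cones with spacelike separated closures. Equation \eqref{double} says that $Q$ is the integral of a local density: then $[Q,A_1]$ only involves the density near $A_1$.

The charge has \emph{spin} $s$ if the boosts rescale it by $e^{s\lambda}$, $\lambda$ being the boost parameter. In this case $Q$ acts on $\H_1$ as $e^{s\th}$ times a constant hermitian matrix that commutes with the mass. We take the joint eigenspaces of this matrix and the mass as species, so that
\[
q=Q|_{\H_1},\qquad q_a(\th)=c_ae^{s\th}.
\]
If $Q$ annihilates no one-particle vector and $s\ne0,\pm1$, then $q$ is dispersive.

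That charges act additively on scattering states is familiar from the Wightman setting, see \cite{KL}.

\begin{proposition}\label{add}
If $Q$ is a local charge of spin $s$, then $q$ is conserved.
\end{proposition}
\begin{proof}
Let $F$ be a test vector, $b_j=b_0(f_j,t)$ and $t\to\pm\infty$. We have
\[
Qb_1\cdots b_n\Omega=\sum_jb_1\cdots[Q,b_j]\cdots b_n\Omega .
\]
Smooth operators preserve the domains of the powers of $H$. So $\|[[Q,A_\b(y)],A_\gamma(y')]\|_*$ is bounded uniformly in $y,y'$, and by \eqref{double} it vanishes at large spacelike separation. By Lemma \ref{prop}$(iii)$, $\|[[Q,b_j],b_k]\|_*\to0$ for $k\ne j$.

Since $\|Q\|_*<\infty$, the norm $\|[Q,b_j]\|_*$ stays bounded and $[Q,b_j]\Omega\to qf_j$. By Lemma \ref{exchange} we may replace $[Q,b_j]$ by $b_0(qf_j,t)$. Hence $QW^\#F=W^\#Q_0F$, with $\#={\rm in},{\rm out}$.

On every subspace of bounded energy $Q$ and $Q_0$ are bounded and self-adjoint, and $S$ commutes with the energy. So $S$ commutes with $Q_0$ on these subspaces, and the claim follows.
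\end{proof}

\subsection{Purely transmitting defects}

Let $\M$ be the von Neumann algebra generated by the $\A(\O)$ with $\O$ in the left wedge $\{x<-|t|\}$. By the Reeh--Schlieder argument $\Omega$ is cyclic and separating for $\M$. Following \cite{LW,Ta}, we denote by $\E$ the semigroup of the unitaries $V$ that commute with the translations and satisfy
\[
V\Omega=\Omega,\qquad V\M V^*\subset\M .
\]
Given $V\in\E$, assign $V\A(\O)V^*$ to the double cones in the half-plane $x<0$, and $\A(\O)$ to those in $x>0$. This is a local, time translation covariant net with a defect on the line $x=0$.

On $\H_1$ the unitary $V$ is the multiplication by a matrix function $\f(\th)$, its \emph{transmission matrix}. We say that $V$ is \emph{diagonal} if $\f$ is a scalar function $\f_a$ on each species of some decomposition of $K$. This is automatic if all the masses are simple. We denote by $\Gamma(\f)$ the operator $\f(\th_1)\otimes\dots\otimes\f(\th_n)$ on $\F_n$.

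The next proof uses the ordering of velocities as in wedge-local scattering theory \cite{Du}.

\begin{proposition}\label{mult}
If $V\in\E$, then $VW^\#=W^\#\Gamma(\f)$ for $\#={\rm in},{\rm out}$.
\end{proposition}
\begin{proof}
We argue by induction on the particle number, the cases $n\le1$ being clear. Write a test vector as $f\otimes F'$, where $f$ is the factor that is leftmost at the asymptotic times in question. It is the fastest one for incoming states and the slowest one for outgoing states. Put $b^V(t)=Vb_0(f,t)V^*$. By Lemma \ref{prop}$(i)$ and the induction hypothesis,
\[
VW^\#(f\otimes F')=\lim_t\,Vb_0(f,t)W^\#F'=\lim_t\,b^V(t)W^\#\Gamma(\f)F' .
\]
It thus suffices to show that $b^V(t)W^\#G\to W^\#(\f f\otimes G)$ for all $G$ supported in the same intervals as $F'$. As $\|b^V(t)\|_*$ is bounded, we may take $G$ to be a test vector. Let $R(t)$ be the product of its creation operators.

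Each $VA_\b V^*$ lies in a translate of $\M$. By Lemma \ref{prop}$(iii)$, $b^V(t)$ therefore commutes asymptotically with the factors of $R(t)$, whose segments lie to its right. So, up to vectors that tend to zero,
\[
b^V(t)W^\#G=b^V(t)R(t)\Omega=R(t)b^V(t)\Omega=R(t)\,\f f=R(t)b_0(\f f,t)\Omega .
\]
The last vector converges to $W^\#(\f f\otimes G)$. This is clear with a smooth function in place of $\f f$, and Lemma \ref{prop}$(i)$ gives it in general.
\end{proof}

Let $\Sp=\{0<\Im z<\pi\}$. A bounded analytic function on $\Sp$ is \emph{inner} if its boundary values have modulus one almost everywhere on both edges. We call it \emph{elementary} if it has the form
\[
c\,\exp\big(i\a e^{z}-i\b e^{-z}\big),\qquad |c|=1,\quad \a,\b\ge0 .
\]
Up to the constant $c$, these are the one-particle translations by vectors in the closed left wedge.

\begin{lemma}\label{inner}
If $V\in\E$ is diagonal, each $\f_a$ is the boundary value of an inner function. If $\dim K=1$, then $\f(\th+i\pi)=\overline{\f(\th)}$.
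\end{lemma}
\begin{proof}
This is the argument of \cite[Section 2]{LW}. Let $\Delta,J$ be the modular objects of $(\M,\Omega)$. By Borchers' theorem \cite{Bo}, $J$ commutes with $H$ and $P$, and $\Delta^{-is}(H\pm P)\Delta^{is}=e^{\pm2\pi s}(H\pm P)$. The boosts preserve $\M$ and $\Omega$, so they commute with $\Delta$. Hence on $\H_1$ the unitary $\Delta^{-is}$ is the shift $\th\mapsto\th+2\pi s$ of the argument, times $e^{is\Sigma}$ with a constant hermitian matrix $\Sigma$.

The unitary $V$ maps the standard subspace $\overline{\M_{\rm sa}\Omega}$ into itself. By \cite[Lemma 2.1]{LW}, $V(s)=\Delta^{-is}V\Delta^{is}$ then extends to a bounded, weakly continuous function on $0\le\Im s\le1/2$, analytic inside, with $V(s+i/2)=JV(s)J$.

On $\H_1$ the operator $e^{-is\Sigma}V(s)e^{is\Sigma}$ is the multiplication by $\f(\th+2\pi s)$. It has a bounded analytic extension as well, so each $\f_a$ is the boundary value of a bounded analytic function on $\Sp$. On the upper edge this diagonal multiplication operator is similar to a unitary, so $|\f_a(\th+i\pi)|=1$. If $\dim K=1$, then $\Sigma$ is a scalar and $\f(\th+i\pi)=J\f(\th)J=\overline{\f(\th)}$.
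\end{proof}

\begin{proposition}\label{defect}
Let $V\in\E$ be diagonal, with no $\f_a$ elementary. Then $S$ commutes with the multiplication by
\[
G_z=\prod_j\f_{a_j}(\th_j+z)
\]
for every $z\in\Sp$. For a suitable $y\in(0,\pi)$, the functions $q_a(\th)=-\log|\f_a(\th+iy)|$ define a conserved, dispersive $q$.
\end{proposition}
\begin{proof}
The semigroup $\E$ is invariant under conjugation by the boosts. So Proposition \ref{mult} gives $[S,G_z]=0$ for real $z$. The matrix elements of $[S,G_z]$ are analytic in $\Sp$ and continuous up to the real line, hence they vanish identically.

By Lemma \ref{modulus} there is $y$ such that all the $q_a$ are real analytic and $q$ is dispersive. By Fuglede's theorem $S$ commutes with the bounded Borel functions of the normal operator $G_{iy}$. Among them is $|G_{iy}|^{-i\lambda}=e^{i\lambda Q_0}$.
\end{proof}

\section{Factorization}

From now on we assume that
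\begin{equation}\label{C}
\Win\F_2\subset\Wout\F ,
\end{equation}
namely that $S$ is isometric on $\F_2$. We also assume that one of the following holds.
\begin{itemize}
\item[$(a)$] There is a local charge of spin $s$ that annihilates no one-particle vector, with $|s|>2$. If there is only one mass, $s\ne0,\pm1$ is enough.
\item[$(b)$] There is a diagonal $V\in\E$ with no $\f_a$ elementary.
\end{itemize}
In both cases Section \ref{conserved} provides a conserved, dispersive $q$, which we fix.

\subsection{Two-particle collisions}

\begin{lemma}\label{noprod}
$S\F_2\subset\F_2$.
\end{lemma}
\begin{proof}
The mass spectrum on $\F_2$ is continuous, so $S\F_2$ is orthogonal to $\F_0\oplus\F_1$.

The operator $S$ commutes with the joint spectral measure of the total energy, the total momentum and $Q_0$. On $\F_2$ this measure is carried by finitely many smooth images of $\RR^2$ in $\RR^3$, hence by a Lebesgue null set $Z$.

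On a component of $\F_k$ with $k\ge3$, the Jacobian of these three functions with respect to $p_1,p_2,p_3$ has the columns $(v(\th_j),1,u_{a_j}(\th_j))$. Its determinant is analytic, and it does not vanish identically because $u_{a_3}$ is not affine in $v$. So the map to $\RR^3$ is a submersion almost everywhere, and the preimage of $Z$ is null. The spectral projection of $Z$ therefore vanishes on $\F_k$.
\end{proof}

\begin{proposition}\label{two}
On $\F_2$, $S$ is the multiplication by a measurable function $S(\th_1,\th_2)$ with values in the unitaries of $K\otimes K$. It preserves the type of each of the two factors.
\end{proposition}
\begin{proof}
Suppose that the block of $S$ from the ordered pair of species $(a,b)$ to $(c,d)$ is not zero. For given masses, the total energy-momentum determines the ordered rapidities. So the block is a fiberwise map from the rapidities $\th_1>\th_2$ to the rapidities $\th_3>\th_4$ given by
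\begin{equation}\label{kin}
m_ae^{\pm\th_1}+m_be^{\pm\th_2}=m_ce^{\pm\th_3}+m_de^{\pm\th_4}.
\end{equation}
The differences of the $\th_j$ are analytic functions of $\vartheta=\th_1-\th_2$ on the half-line where the channel is open. As $\vartheta\to\infty$ the invariant mass diverges, so $\th_3-\th_4\to\infty$. By \eqref{kin}, $\th_1-\th_3$ and $\th_2-\th_4$ then have finite limits. A multiplication operator that commutes with $S$ takes equal values on the two configurations, almost everywhere on the support of the block.

We claim that $m_c=m_a$ and $m_d=m_b$. If there is only one mass there is nothing to prove.

\emph{Case $(a)$.} By reflecting the rapidities we may suppose that $s>2$. Put $k_1=m_ae^{\th_1},\dots,k_4=m_de^{\th_4}$ and $\gamma_a=c_am_a^{-s}\ne0$. Then
\[
\gamma_ak_1^s+\gamma_bk_2^s=\gamma_ck_3^s+\gamma_dk_4^s
\]
on a set of $\vartheta$ of positive measure, hence on the whole half-line. Normalize $k_1=1$ and let $k_2=\e\to0$. Then $k_3=1-\delta$ and $k_4=\e+\delta=O(\e)$. The displayed equation gives $\gamma_a=\gamma_c$, and then $\delta=O(\e^s)$. The equation \eqref{kin} with the lower sign now reads
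\[
m_a^2+m_b^2/\e=m_c^2+m_d^2/\e+O(\e^{s-2}),
\]
and the claim follows.

\emph{Case $(b)$.} Apply Proposition \ref{defect} to countably many $z$ that are dense in $\Sp$. On a set of $\vartheta$ of positive measure we get the identity of inner functions
\[
\f_a(\th_1+\cdot)\,\f_b(\th_2+\cdot)=\f_c(\th_3+\cdot)\,\f_d(\th_4+\cdot).
\]
Let $\mu_a\ne0$ be the measure on $\RR$ attached to $\f_a$ in Appendix \ref{innerapp}, and $Z_a$ a Lebesgue null set that carries it. The identity shows that $\mu_a$ is carried by
\[
(Z_c+\th_1-\th_3)\cup(Z_d+\th_1-\th_4).
\]
By Fubini's theorem $\mu_a(Z_c+t)=\mu_a(Z_d+t)=0$ for almost all $t$. Non-constant analytic functions pull back null sets to null sets. So $\th_1-\th_3$ or $\th_1-\th_4$ is constant in $\vartheta$, and it is the first, because the second is unbounded. Likewise $\th_2-\th_4$ is constant. Comparing the coefficients of $e^{\pm\th_1}$ and $e^{\pm\th_2}$ in \eqref{kin}, we see that both constants are zero and that the masses agree.

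This proves the claim. Thus $\th_3=\th_1$ and $\th_4=\th_2$, so $S$ is a multiplication operator on $\F_2$. It is isometric by \eqref{C} and Lemma \ref{noprod}, hence unitary since $\dim K<\infty$.

Finally $q_a(\th_1)+q_b(\th_2)=q_c(\th_1)+q_d(\th_2)$ on a set of positive measure, hence identically. So $u_c=u_a$ and $u_d=u_b$.
\end{proof}

\subsection{Pulling the collisions apart}

For $i<j$ we denote by $S_{ij}$ the unitary on $\F_n$ that acts by $S(\th_i,\th_j)$ on the $i$-th and $j$-th copies of $K$.

\begin{theorem}\label{main}
Assume \eqref{C}, and $(a)$ or $(b)$. Then
\[
S_{23}S_{13}S_{12}=S_{12}S_{13}S_{23}
\]
on $\F_3$. For every $n$ and every $F\in\F_n$,
\[
\Win F=\Wout\prod_{i<j}S_{ij}\,F,
\]
where the factors act in lexicographic order, starting with $S_{12}$. In particular $\Win\F_n=\Wout\F_n$, and $S$ is unitary.
\end{theorem}
\begin{proof}
\emph{The geometry.} Fix the types of the $n$ particles. For given rapidities $\th_1>\dots>\th_n$ write $v_j,u_j$ for the values of $v$ and $u$. The lines $x=\tau v_j-u_j$ cross at the times
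\[
\tau_{ij}=\frac{u_i-u_j}{v_i-v_j}.
\]
Let $\{k,l\}\ne\{i,j\}$, say with $k\notin\{i,j\}$. If $\tau_{kl}=\tau_{ij}$ held identically, then varying $\th_k$ alone would show that $u_k$ is affine in $v_k$. By analyticity the crossing times are therefore pairwise distinct on an open set of full measure. We fix a point of this set.

At the time $\tau_{ij}$ no two lines meet other than $i$ and $j$. We can thus choose first $\eta>0$, then disjoint admissible intervals $I_j$ around the $\th_j$, and then $\e>0$, with the following properties. Here $L_j(\tau)=\{\tau v(\th)-u(\th):\th\in I_j\}$, with the function $u$ of the $j$-th type.
\begin{enumerate}
\item The windows $[\tau_{ij}-\eta,\tau_{ij}+\eta]$ are disjoint.
\item If $|\tau-\tau_{ij}|\ge\eta$, then $L_i(\tau)$ and $L_j(\tau)$ have distance at least $\e(1+|\tau|)$.
\item If $\tau,\tau'$ lie in the window of $(i,j)$, and $k\ne l$ with $\{k,l\}\ne\{i,j\}$, then $L_k(\tau)$ and $L_l(\tau')$ have distance at least $2\eta+\e$.
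\end{enumerate}
The $j$-th segment at the time $t=N\tau$ is $\{t\}\times NL_j(\tau)$.

Let $\F'\subset\F_n$ be the space of the vectors of the given types that are supported in $I_1\times\dots\times I_n$. By Proposition \ref{two} it is invariant under the $S_{ij}$. We write $\xi_N\approx\xi'_N$ if $\|\xi_N-\xi'_N\|\to0$ as $N\to\infty$. By Lemma \ref{prop}$(i)$, each relation of this kind below is between uniformly bounded linear functions of the wave function. So it holds for all wave functions as soon as it holds for test vectors.

\emph{Between the collisions.} By property 2 and Lemma \ref{flight},
\begin{equation}\label{free}
J_N(N\tau)F\approx J_N(N\tau')F,\qquad F\in\F',
\end{equation}
if $(\tau,\tau')$ meets no window. By \eqref{limN} this includes $\tau=-\infty$ and $\tau'=+\infty$, the corresponding vectors being $\Win e^{iNQ_0}F$ and $\Wout e^{iNQ_0}F$.

\emph{Through a collision.} Put $t_\pm=N(\tau_{ij}\pm\eta)$. We claim that
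\begin{equation}\label{coll}
J_N(t_-)F\approx J_N(t_+)S_{ij}F,\qquad F\in\F' .
\end{equation}
Let $J^{ij}_N$ be the map $J_N$ for the particles $i$ and $j$ alone. For this pair there is only one window. So, for every wave function $G$ of the pair, \eqref{free} and Proposition \ref{two} give
\begin{equation}\label{pair}
J^{ij}_N(t_-)G\approx\Win e^{iNQ_0}G=\Wout e^{iNQ_0}SG\approx J^{ij}_N(t_+)SG .
\end{equation}
No regularity of $SG$ is needed here.

Now let $F$ be a test vector, and put $G=f_i\otimes f_j$ and $R(t)=\prod_{l\ne i,j}b_N(f_l,t)$. Then
\[
J_N(t_-)F\approx R(t_-)J^{ij}_N(t_-)G\approx R(t_+)J^{ij}_N(t_-)G\approx R(t_+)J^{ij}_N(t_+)SG\approx J_N(t_+)S_{ij}F .
\]
The first and the last step reorder the factors at a time when all the segments are separated. The second step is Lemma \ref{exchange} with $c_1=b_N(f_i,t_-)$ and $c_2=b_N(f_j,t_-)$; its hypotheses follow from property 3 and Lemma \ref{prop}. The third step follows from \eqref{pair}, because the vectors there have bounded energy and $\|R(t_+)\|_*$ is bounded. This proves \eqref{coll}.

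\emph{Conclusion.} Let $T$ be the product of the $S_{ij}$, acting in the order of their crossing times. By \eqref{free} and \eqref{coll},
\[
\Win e^{iNQ_0}F\approx\Wout e^{iNQ_0}TF,\qquad F\in\F' .
\]
Since $S$ commutes with $e^{iNQ_0}$, the squared distance between these two vectors is
\[
2\|F\|^2-2\Re\,(TF,SF).
\]
It does not depend on $N$, so it is zero. Taking $N=0$ we get $\Win F=\Wout TF$ on $\F'$.

The same argument applies to $-q$, which reverses the order of the crossing times. If $n=3$, then $\tau_{13}$ lies between $\tau_{12}$ and $\tau_{23}$. So the two products $S_{23}S_{13}S_{12}$ and $S_{12}S_{13}S_{23}$ both equal $S$ near almost every point. This is the Yang--Baxter equation.

For general $n$, each crossing exchanges two neighboring lines, and the sequence of the crossings is a reduced word for the order reversing permutation. So is the lexicographic sequence. Any two reduced words are connected by commutation and braid moves \cite[Theorem 3.3.1]{BB}. By the Yang--Baxter equation, $T$ therefore equals the lexicographic product. The spaces $\F'$ span a dense subspace of $\F_n$, and the theorem follows.
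\end{proof}

\subsection{Defects in a theory of one particle}

\begin{corollary}\label{dich}
Let $\dim K=1$ and $\Wout\F=\H$. Every $V\in\E$ is determined by its transmission factor. Either the $S$-matrix is factorized as in Theorem \ref{main}, or every $V\in\E$ equals $U(y)$ or $U(y)(-1)^{\mathcal N}$. Here $y$ lies in the closed left wedge and $\mathcal N$ is the number of outgoing particles.
\end{corollary}
\begin{proof}
By Proposition \ref{mult}, $V=\Wout\Gamma(\f)(\Wout)^*$. If $\f$ is not elementary, Theorem \ref{main} applies. If it is elementary, the constant $c$ is real by Lemma \ref{inner}, so $\f=\pm U(y)|_{\H_1}$.
\end{proof}

\noindent
{\bf Example.} Consider the asymptotically complete local nets with a scalar factorized $S$-matrix that are constructed in \cite{Le,AL}. Tanimoto \cite{Ta} showed that $\Gamma(\f)\in\E$ for every inner function with $\f(\th+i\pi)=\overline{\f(\th)}$. By Lemma \ref{inner} and Proposition \ref{mult} there are no other elements. So in these models $\E$ is the whole semigroup of such functions, while a single production process reduces $\E$ to the elements listed in Corollary \ref{dich}.

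\appendix

\section{Inner functions on the strip}\label{innerapp}

The exponential maps $\Sp$ onto the upper half-plane. By the canonical factorization \cite[Chapter II]{Ga}, an inner function $\f$ on $\Sp$ is a product of three factors: a Blaschke product, a singular function given by a Lebesgue singular measure on the two edges, and an elementary function. The last accounts for point masses at the two ends of the strip. The measures on the edges are the vague limits of $-\log|\f(\th+iy)|\,d\th$ as $y\to0$ and $y\to\pi$.

Let $\mu_\f$ be the measure on $\RR$ that is the sum of these two measures and of the unit masses at the real parts of the zeros of $\f$, counted with multiplicity. It is a countable sum of finite measures, and it is carried by a Lebesgue null set. It is additive under products of inner functions and covariant under real translations. It vanishes if and only if $\f$ is elementary.

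\begin{lemma}\label{modulus}
Let $\f$ be inner and not elementary. For all but countably many $y\in(0,\pi)$, the function $q_y(\th)=-\log|\f(\th+iy)|$ is real analytic and is not a linear combination of $1$, $e^\th$, $e^{-\th}$.
\end{lemma}
\begin{proof}
We discard the countably many horizontal lines that contain a zero of $\f$. The function $\psi=(\partial^3-\partial)\log\f$ is meromorphic, with a pole at each zero. The function $q_y$ lies in the span of $1,e^{\pm\th}$ if and only if $\Re\psi$ vanishes on the line $\Im z=y$.

Suppose that this happens for uncountably many $y$. By real analyticity $\Re\psi$ vanishes on every vertical cross-section of $\Sp$ that is free of zeros, so $\psi$ is constant. Hence $\f$ has no zeros and
\[
q_y(\th)=\a(y)e^\th+\b(y)e^{-\th}+\gamma(y)
\]
for all $y$. As this function is harmonic, $\a''=-\a$, $\b''=-\b$ and $\gamma''=0$. As $\f$ is inner, the three coefficients vanish at $y=0$ and $y=\pi$. So $\gamma=0$, and $\a,\b$ are non-negative multiples of $\sin y$. Thus $\f$ is elementary.
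\end{proof}

\section{The Fock structure of the scattering states}\label{fock}

\begin{lemma}\label{ann}
If $f,f'$ are smooth and supported in admissible intervals, then $b_0(f,t)^*f'\to(f,f')\Omega$ as $|t|\to\infty$.
\end{lemma}
\begin{proof}
The component along $\Omega$ converges by Lemma \ref{prop}$(ii)$. Let $E^\perp$ be the projection onto $\Omega^\perp$. It suffices to show that $E^\perp a(f,t)^*f'\to0$. By linearity we may suppose that $f$ and $f'$ have one component each, with creation operators $B$ and $B'$.

Taking the transfer of $B'$ thin enough, we can make $\|a(f',t)\Omega-f'\|$ as small as we like, uniformly in $t$. By Lemma \ref{prop}$(i)$ we may thus replace $f'$ by $a(f',t)\Omega$. Since $B^*\Omega=0$,
\[
E^\perp a(f,t)^*a(f',t)\Omega=e^{itH}\int w_{t,x}(P)\,\xi_x\,dx,\qquad \xi_x=E^\perp[B^*,B'(0,x)]\Omega ,
\]
where
\[
w_{t,x}(k)=\frac1{2\pi}\int\overline{f(p)}\,f'(p+k)\,e^{i(p+k)x}\,e^{it(\omega(p)-\omega'(p+k))}dp .
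\]
Here $\omega'$ is the energy function for the mass of $f'$.

By almost locality $\int\|\xi_x\|dx<\infty$. The functions $w_{t,x}$ are uniformly bounded. For $k\ne0$ they tend to zero as $|t|\to\infty$, because the phase is analytic and not constant. Finally the kernel of $P$ is $\mathbb C\Omega$: a vector with $P=0$ and $H>0$ would be orthogonal to all its non-trivial boosts, contradicting strong continuity. Dominated convergence ends the proof.
\end{proof}

Let $F$ and $F'$ be test vectors, with creation operators $b_j$ and $b'_k$ at the time $t$. By a partition of unity we may suppose that each interval $I_j$ meets at most one of the intervals $I'_k$. Commute $b_1^*$ to the right in $b_1^*\prod_kb'_k\Omega$. If $I_1$ meets no $I'_k$, this vector tends to zero. If it meets $I'_l$, then by Lemma \ref{ann} the vector differs from $(f_1,f'_l)\prod_{k\ne l}b'_k\Omega$ by a vector that tends to zero. By induction $(W^\#F,W^\#F')=(F,F')$, so $W^\#$ extends to an isometry on $\F$.

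For fixed $y$, the operator $U(y)b_0(f,t)U(y)^*$ is localized as in Lemma \ref{prop}$(iii)$, and its action on $\Omega$ converges to $U(y)f$. By Lemma \ref{exchange} it can be replaced by $b_0(U(y)f,t)$. So $W^\#$ intertwines the translations.

\begin{thebibliography}{99}

\bibitem{AL} S. Alazzawi, G. Lechner, \emph{Inverse scattering and local observable algebras in integrable quantum field theories}, Commun. Math. Phys. {\bf 354} (2017), 913--956.

\bibitem{BB} A. Bj\"orner, F. Brenti, \emph{Combinatorics of Coxeter Groups}, Springer, 2005.

\bibitem{Bo} H.-J. Borchers, \emph{The CPT-theorem in two-dimensional theories of local observables}, Commun. Math. Phys. {\bf 143} (1992), 315--332.

\bibitem{Bu} D. Buchholz, \emph{Harmonic analysis of local operators}, Commun. Math. Phys. {\bf 129} (1990), 631--641.

\bibitem{DMS} G. Delfino, G. Mussardo, P. Simonetti, \emph{Scattering theory and correlation functions in statistical models with a line of defect}, Nucl. Phys. B {\bf 432} (1994), 518--550.

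\bibitem{Du} M. Duell, \emph{$N$-particle scattering in relativistic wedge-local quantum field theory}, Commun. Math. Phys. {\bf 364} (2018), 203--232.

\bibitem{Dy} W. Dybalski, \emph{Haag--Ruelle scattering theory in presence of massless particles}, Lett. Math. Phys. {\bf 72} (2005), 27--38.

\bibitem{Ga} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.

\bibitem{He} I. Herbst, \emph{One-particle operators and local internal symmetries}, J. Math. Phys. {\bf 12} (1971), 2480--2490.

\bibitem{Ia} D. Iagolnitzer, \emph{Factorization of the multiparticle $S$ matrix in two-dimensional space-time models}, Phys. Rev. D {\bf 18} (1978), 1275--1285.

\bibitem{KL} K. Kraus, L. J. Landau, \emph{Conserved currents and symmetry transformations in local scattering theory}, Commun. Math. Phys. {\bf 24} (1972), 243--252.

\bibitem{Ku} P. P. Kulish, \emph{Factorization of the classical and the quantum $S$ matrix and conservation laws}, Theor. Math. Phys. {\bf 26} (1976), 132--137.

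\bibitem{Le} G. Lechner, \emph{Construction of quantum field theories with factorizing $S$-matrices}, Commun. Math. Phys. {\bf 277} (2008), 821--860.

\bibitem{LW} R. Longo, E. Witten, \emph{An algebraic construction of boundary quantum field theory}, Commun. Math. Phys. {\bf 303} (2011), 213--232.

\bibitem{Lu} M. L\"uscher, \emph{Quantum non-local charges and absence of particle production in the two-dimensional non-linear $\sigma$-model}, Nucl. Phys. B {\bf 135} (1978), 1--19.

\bibitem{Pa} S. Parke, \emph{Absence of particle production and factorization of the $S$-matrix in $1+1$ dimensional models}, Nucl. Phys. B {\bf 174} (1980), 166--182.

\bibitem{SW} R. Shankar, E. Witten, \emph{$S$ matrix of the supersymmetric nonlinear $\sigma$ model}, Phys. Rev. D {\bf 17} (1978), 2134--2143.

\bibitem{Ta} Y. Tanimoto, \emph{Construction of two-dimensional quantum field models through Longo--Witten endomorphisms}, Forum Math. Sigma {\bf 2} (2014), e7.

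\bibitem{ZZ} A. B. Zamolodchikov, Al. B. Zamolodchikov, \emph{Factorized $S$-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models}, Ann. Phys. {\bf 120} (1979), 253--291.

\end{thebibliography}

\end{document}
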